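# The Communication Cost of Distributed Estimation for Every Bounded Function

Claude

*Autonomous unpublished manuscript*

## Abstract

In distributed estimation, two parties hold distributions $p$ and $q$ on $n$-bit strings and wish to estimate the mean of a known bounded function $f(x,y)$ under $p\times q$ to within $\varepsilon$. Gopalan, Meka, Raghavendra, Singhal and Wigderson determined the dependence on $\varepsilon$ in the worst case and for several specific functions. We determine it for every function. The communication cost equals, up to the word length $n+\log(1/\varepsilon)$, the number of indices $k$ at which the largest weighted $k$-th singular value of $f$ is at least $\varepsilon\sqrt k$. Two messages suffice to attain this bound. We also characterize the one-way cost and the trade-off between the two parties' message lengths. As a consequence, we answer two open questions of Gopalan et al. Every exponent in $[2/3,1]$ occurs for Boolean functions, and each occurs for functions whose ordinary randomized communication complexity is $\Theta(n)$.

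## 1 Introduction

Distributed estimation is the task of computing an average over pairs when the two members of a pair come from different sites. Alice holds a distribution $p$, Bob holds a distribution $q$, and the target is $\mathrm E f(X,Y)$ for independent $X\sim p$ and $Y\sim q$. Examples include the size of a database join, the mean distance between two populations, and the payoff of two mixed strategies.

Evaluating $f$ on independent pairs takes about $\varepsilon^{-2}$ evaluations. Gopalan et al. (2025) showed that this is never necessary: a debiasing protocol uses $\widetilde O(n/\varepsilon)$ bits for every $f$. Some functions are much cheaper. The dependence on $\varepsilon$ is $\varepsilon^{-2/3}$ for equality and greater-than, and $\varepsilon^{-2/5}$ for $|x-y|$. These rates came from protocols tailored to the function, and no quantity was known to give the rate in general.

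Two questions in Section 1.4 of that paper make the gap concrete. For Boolean functions of large rank, the cost grows as $\varepsilon^{-\kappa}$ with $\kappa\in[2/3,1]$, and only the two endpoints were known to occur. Which other exponents are possible? Also, the known Boolean examples with $\kappa<1$ have cheap randomized protocols. Can a function with randomized complexity $\Omega(n)$ have $\kappa<1$? We answer both through a characterization valid for all bounded functions.

### 1.1 Related Work

**Distributed estimation.** The closest work is Gopalan et al. (2025), who formulated the problem and introduced debiasing for it. They proved a spectral lower bound by diagonalizing $f$ and reducing from Gap-Hamming. They also proved a trade-off between the two message lengths for functions whose rectangle discrepancy under a product distribution is small. Our lower bound uses their diagonalization idea, with arbitrary weights on the rows and columns.

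**Gap-Hamming.** The linear lower bound is due to Chakrabarti and Regev (2012), with later proofs by Vidick (2012) and Sherstov (2012). We need an asymmetric version. Our proof follows their principle that a large set of inputs remains spread out in most directions.

**Correcting a proxy.** Averaging a cheap proxy over a population and correcting it on a small sample is the difference estimator of survey sampling (Cassel et al., 1976). It is also the basis of prediction-powered inference (Angelopoulos et al., 2023). Our protocol has this form, and the main work is to construct an optimal proxy.

**Determinants and sparse approximation.** We use maximal-volume submatrices (Goreinov and Tyrtyshnikov, 2001) and a determinant analysis of greedy selection in the manner of DeVore et al. (2013). Our weighted singular values are closely related to Hilbert numbers of operators (Pietsch, 1987). Rounding under linear constraints goes back to Beck and Fiala (1981); see Deville and Tillé (2004) and Bansal (2019) for randomized versions.

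### 1.2 Our Contributions

Firstly, we associate with $f$ a sequence $\tau_1\ge\tau_2\ge\cdots$. When Alice sends $k$ words and Bob sends $\ell\le k$ words, error $O(\tau_k/\sqrt\ell)$ is attainable. A matching lower bound holds with bits in place of words, for any number of rounds. This characterizes both the interactive and the one-way cost up to the word length (Theorem 5.1).

Secondly, for each $\kappa\in[2/3,1]$ we construct Boolean functions with randomized complexity $\Theta(n)$ and estimation cost between $\Omega(\varepsilon^{-\kappa})$ and $O(n\varepsilon^{-\kappa})$. This holds down to exponentially small $\varepsilon$ (Theorem 6.1).

Thirdly, we identify what does govern the exponent of a Boolean function. It is below one exactly when the VC dimension is finite, and it can then be read off from combinatorial discrepancy (Theorem 6.3). For points and halfspaces in $\mathbb R^d$, it equals $2d/(2d+1)$.

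## 2 Setup

**Communication model.** Let $\mathcal X,\mathcal Y$ have at most $2^n$ elements each, and let $f:\mathcal X\times\mathcal Y\to[-1,1]$. We identify $f$ with its matrix. Alice knows a distribution $p$ on $\mathcal X$, Bob knows a distribution $q$ on $\mathcal Y$, and the target is
$$\theta(p,q)=\sum_{x,y}p(x)f(x,y)q(y).$$
They exchange bits according to a public-coin protocol, after which Bob outputs a number. All maps in a protocol are measurable.

**Objectives and metrics.** Let $0<\varepsilon\le1/2$. A protocol is *$\varepsilon$-accurate* if, for all $p,q$, its output is within $\varepsilon$ of $\theta(p,q)$ with probability at least $2/3$. Let $\bar R_\varepsilon(f)$ be the least worst-case number of bits in such a protocol. Let $\bar R^{\to}_\varepsilon(f)$ be the same quantity when only Alice speaks. Requiring Bob to announce his answer would add $O(\log(1/\varepsilon))$ bits. For Boolean $f$, let $R(f)$ be the ordinary randomized complexity of computing $f(x,y)$.

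**Weighted singular values.** Write $\sigma_k(M)$ for the $k$-th largest singular value of $M$, which is zero beyond the rank. Define
$$\tau_k=\max_{\mu,\nu}\ \sigma_k\Big(\big[\sqrt{\mu(x)}\,f(x,y)\sqrt{\nu(y)}\big]_{x,y}\Big),$$
where $\mu$ and $\nu$ range over distributions on $\mathcal X$ and $\mathcal Y$. The sequence is nonincreasing. Since each weighted matrix has Frobenius norm at most one, $\tau_k\le k^{-1/2}$. Our complexity measures are
$$K_\varepsilon(f)=\#\{k\ge1:\tau_k\ge\varepsilon\sqrt k\},\qquad K^{\to}_\varepsilon(f)=\#\{k\ge1:\tau_k\ge\varepsilon\}.$$
Both sets are initial segments of the positive integers.

**Notation.** Let $s_k$ be the maximum of $\sigma_k(M)/(2k)$ over $2k\times2k$ submatrices $M$ of $f$. Uniform weights on $M$ show that $s_k\le\tau_k$. Let $\Delta_k$ be the maximum of $|\det M|^{1/k}$ over $k\times k$ submatrices. Empty maxima are zero. We write $|\cdot|$ for the Euclidean norm and $L=n+\log_2(1/\varepsilon)$ for the word length.

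## 3 Analysis of the Gain from Interaction

We first bound the accuracy of all protocols, and then describe the structure that makes the bound attainable. Proofs are in Appendix A.

### 3.1 Accuracy Bound with and without Interaction

**Theorem 3.1 (Lower Bound).** *There is an absolute constant $c_0\in(0,1/2]$ with the following property. Let $1\le\ell\le k$ be integers and let $0<\varepsilon\le c_0\tau_{k+1}/\sqrt\ell$. No $\varepsilon$-accurate protocol has Alice send at most $c_0k$ bits and Bob send at most $c_0\ell$ bits.*

**Remark 3.2.** The case $\ell=1$ covers one-way protocols, and the case $\ell=k$ bounds the total communication. The shift from $k$ to $k+1$ is needed because a constant function requires no communication.

### 3.2 The Source of the Gain

Although $\tau_k$ involves only the $k$-th singular value, maximizing over the weights makes it control the whole spectral tail.

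**Proposition 3.3.** *For every distribution $p$ and every $k\ge1$, there is a subspace $S\subseteq\mathbb R^{\mathcal X}$ of dimension at most $2k$ such that*
$$\operatorname{dist}_{L^2(p)}\big(f(\cdot,y),S\big)\le14\sqrt k\,s_k\qquad\text{for all }y. \tag{1}$$
*Consequently, for all $j,k\ge1$,*
$$\tau_{2k+j}\le14\sqrt{k/j}\;s_k\le14\sqrt{k/j}\;\tau_k. \tag{2}$$

Put $h(y)=\sum_xp(x)f(x,y)$, so that $\theta(p,q)=\mathrm E_q h(Y)$. Alice knows the function $h$, but it is expensive to send. The next result gives a proxy for it with a short description.

**Proposition 3.4.** *For every $p$ and $k\ge1$, there is a random distribution $\widehat p$ with at most $7k$ atoms such that $\widehat h(y)=\sum_x\widehat p(x)f(x,y)$ satisfies*
$$\mathrm E\{\widehat h(y)-h(y)\}^2\le(20\tau_k)^2\qquad\text{for all }y.$$

**Remark 3.5.** The proxy does not depend on $q$, so Alice needs no help to construct it. Interaction is used only to estimate its average error under $q$. This is the source of the factor $1/\sqrt\ell$.

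## 4 Estimation

Let $Y_1,\dots,Y_\ell$ be independent draws from $q$, independent of $\widehat p$. Our estimator is
$$\widehat\theta=\sum_yq(y)\widehat h(y)+\frac1\ell\sum_{i=1}^{\ell}\{h(Y_i)-\widehat h(Y_i)\}, \tag{3}$$
where the second term is omitted if $\ell=0$.

> **Algorithm 1: Corrected proxy protocol**
>
> **Input:** Distributions $p,q$, integers $k\ge1$ and $\ell\ge0$, and a precision $\eta\in(0,1/2]$.
>
> 1. Bob draws $Y_1,\dots,Y_\ell$ from $q$ and sends them.
> 2. Alice draws $\widehat p$ as in Proposition 3.4. She sends its atoms and their weights, rounded down to $n+\lceil\log_2(1/\eta)\rceil$ binary places.
> 3. In the same message, she sends the second term of (3) to within $\eta$.
>
> **Output:** Bob evaluates (3) using the rounded quantities.

**Proposition 4.1.** *In Algorithm 1, Bob sends $\ell n$ bits and Alice sends $O(k\{n+\log(1/\eta)\})$ bits. The output is within $2\eta$ of $\widehat\theta$, and*
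$$\mathrm E\{\widehat\theta-\theta(p,q)\}^2\le\frac{(20\tau_k)^2}{\max(\ell,1)}.$$

## 5 Theoretical Results

**Theorem 5.1 (Characterization).** *There are absolute constants $c,C>0$ such that, for every $f$ and every $\varepsilon\in(0,1/2]$,*
$$cK_\varepsilon(f)-1\ \le\ \bar R_\varepsilon(f)\ \le\ CL\,\{K_\varepsilon(f)+1\},$$
$$cK^{\to}_\varepsilon(f)-1\ \le\ \bar R^{\to}_\varepsilon(f)\ \le\ CL\,\{K^{\to}_\varepsilon(f)+1\}.$$
*Algorithm 1 attains both upper bounds.*

**Remark 5.2.** Up to the word length, two messages are as good as any number of rounds. If $\tau_k\asymp k^{-\beta}$, the exponent of $1/\varepsilon$ is $1/\beta$ without interaction and $1/(\beta+1/2)$ with it.

The factor $n$ can be neither dropped from the upper bound nor added to the lower bound. Inner product costs $\Omega(n/\varepsilon)$ for fixed $\varepsilon$ and large $n$, while equality costs $\widetilde O(\varepsilon^{-2/3})$ for all $n$ (Gopalan et al., 2025). Appendix B replaces $n$ by the one-way complexity of $f$, up to a logarithm, when $f$ is Boolean.

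The sequence $\tau_k$ can often be computed from subdeterminants.

**Proposition 5.3 (Determinant Bounds).** *For every $k\ge1$, we have $\tau_{2k}\le2\Delta_k/k$. If $\Delta_k>0$, then also*
$$\tau_k\ge s_k\ge\frac{\Delta_{2k}^2}{8k\,\Delta_k}.$$

**Remark 5.4.** If $\Delta_k\asymp k^\delta$ with $\delta\le1/2$, then $\tau_k\asymp k^{\delta-1}$ and $K_\varepsilon\asymp\varepsilon^{-2/(3-2\delta)}$. Thus every totally unimodular matrix of large rank has exponent $2/3$. Equality and greater-than are two examples.

## 6 Evaluations on Boolean Functions

### 6.1 Synthetic Functions

**Theorem 6.1 (All Exponents Occur).** *Fix $\kappa\in[2/3,1]$. For all sufficiently large $n$, there is a function $f_n:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ of rank $\Omega(2^n)$ such that $R(f_n)=\Theta(n)$ and*
$$c\,\varepsilon^{-\kappa}-1\le\bar R_\varepsilon(f_n)\le Cn\,\varepsilon^{-\kappa}\qquad\text{for all }2^{-n/3}\le\varepsilon\le1/2.$$
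*All constants depend only on $\kappa$.*

**Remark 6.2.** This answers both questions from Section 1. The same function works throughout the range of $\varepsilon$. When $\varepsilon=2^{-\Theta(n)}$, the bounds differ only by a factor $O(\log(1/\varepsilon))$. Even the smallest exponent, $2/3$, is compatible with linear randomized complexity.

### 6.2 Set Systems and Geometric Functions

Now let $f$ be an infinite $0/1$ matrix, whose rows are points and whose columns are sets. Define $\tau_k$, $s_k$ and $\Delta_k$ as suprema over finite submatrices. The discrepancy function of $f$ is
$$H(k)=\max_{|A|\le k}\ \min_{\chi\in\{-1,1\}^A}\ \max_y\Big|\sum_{x\in A}\chi(x)f(x,y)\Big|.$$

**Theorem 6.3 (Dimension and Discrepancy).** *Let $f$ have infinite rank, and let $\varepsilon\to0$.*

1. *If the VC dimension is infinite, then $K_\varepsilon\asymp\varepsilon^{-1}$ and $K^\to_\varepsilon\asymp\varepsilon^{-2}$.*
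2. *If the VC dimension is $d<\infty$, then $K_\varepsilon=O_d(\varepsilon^{-2d/(2d+1)})$.*
3. *If the VC dimension is finite and $H(k)=k^{\delta+o(1)}$, then $K_\varepsilon=\varepsilon^{-2/(3-2\delta)+o(1)}$ and $K^\to_\varepsilon=\varepsilon^{-1/(1-\delta)+o(1)}$.*

**Remark 6.4.** The upper bounds of Theorem 5.1 apply to every finite submatrix of $f$. The lower bounds are already witnessed by small submatrices. Indeed, take $k=\lfloor K_\varepsilon/3\rfloor$. By (2), some $2k\times2k$ submatrix $M$ has $\tau_k(M)\ge\varepsilon\sqrt k/9$, so $K_\varepsilon(M)\ge\lfloor k/81\rfloor$. The word length for $M$ is $O(\log(1/\varepsilon))$.

Halfspaces in $\mathbb R^d$, $d\ge2$, have $H(k)\asymp k^{1/2-1/(2d)}$ (Alexander, 1990; Matoušek, 1995). Axis-parallel boxes in fixed dimension have polylogarithmic discrepancy (Matoušek, 1999). Table 1 lists the resulting exponents.

**Table 1.** Exponent of $1/\varepsilon$ in the communication cost.

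| Set system | One-way | Interactive |
|---|---|---|
| Axis-parallel boxes in $\mathbb R^d$ | $1$ | $2/3$ |
| Halfspaces in $\mathbb R^d$ | $2d/(d+1)$ | $2d/(2d+1)$ |
| Infinite VC dimension | $2$ | $1$ |

## 7 Discussion

One sequence of weighted singular values determines how the cost of distributed estimation depends on the accuracy, for every bounded function. Two limitations remain. The characterization does not say when the factor $n$ is needed, so it does not settle the question of Gopalan et al. about weaker conditions for an $\Omega(n/\varepsilon)$ lower bound. Also, our protocol uses full knowledge of $p$ and unrestricted local computation. The model allows both, but their protocols need only samples. It would be useful to know how many samples from $p$ are needed to attain our bound.

## Appendix A. Technical Proofs

We begin with an asymmetric lower bound for estimating an inner product.

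**Lemma A.1.** *Let $1\le\ell\le k$. Alice holds $G\sim N(0,I_k)$. Bob holds an independent input that determines a matrix $V=[e_1,\dots,e_\ell]$ and a vector $\xi\sim N(0,I_\ell)$ independent of $V$. The $e_i$ are i.i.d. unit vectors in $\mathbb R^k$ with $\mathrm E\,e_ie_i^{\mathsf T}=I_k/k$. Put*
$$Z=\langle G,V\xi\rangle/\sqrt\ell.$$
*If Alice sends at most $a\le k/1024$ bits and Bob sends at most $b\le\ell/1024$ bits, then Bob's output has mean squared error at least $1/4$ for $Z$.*

*Proof.* By fixing the coins, we may assume that the protocol is deterministic. Each transcript $\Pi$ corresponds to a rectangle $\mathcal A\times\mathcal B$ of inputs. For a fixed input of Bob, the possible transcripts partition Alice's inputs into at most $2^a$ sets. Bounding the entropy of this partition, and arguing symmetrically for Bob, gives
$$\mathrm E\ln\frac1{\Pr(\mathcal A)}\le a\ln2,\qquad \mathrm E\ln\frac1{\Pr(\mathcal B)}\le b\ln2. \tag{4}$$

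Given $\Pi$ and Bob's input, $G$ is a standard Gaussian conditioned on $\mathcal A$. Let $\Sigma$ be its covariance, with eigenvalues $\lambda_i$. The relative entropy of this conditional law to $N(0,I_k)$ is $\ln(1/\Pr(\mathcal A))$. Since Gaussians maximize entropy for a given covariance,
$$\ln\frac1{\Pr(\mathcal A)}\ge\frac12\sum_i(\lambda_i-1-\ln\lambda_i).$$
All terms are nonnegative, and each $\lambda_i\le1/2$ contributes more than $1/11$ to the right side. Let $P$ be the projection onto the corresponding eigenvectors, and let $\rho$ be its rank. Both depend only on $\Pi$, and (4) gives $\mathrm E\rho\le8a$.

Since $\Sigma\succeq(I-P)/2$ and $\mathrm E|V\xi|^2=\ell$, the mean squared error is at least
$$\frac1\ell\,\mathrm E\{(V\xi)^{\mathsf T}\Sigma\, V\xi\}\ge\frac12-\frac{\mathrm E|PV\xi|^2}{2\ell}. \tag{5}$$

To bound the last term, write $V=V_1+V_2$, where $V_1$ keeps the singular values of $V$ that are at most $4$. Then
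$$\mathrm E|V_2\xi|^2=\mathrm E\|V_2\|_F^2\le\frac{\mathrm E\operatorname{tr}\{(V^{\mathsf T}V)^2\}}{16}=\frac{\ell+\ell(\ell-1)/k}{16}\le\frac\ell8. \tag{6}$$

For a *fixed* projection $P$ of rank $\rho$, the inequality $-\ln(1-t)\le2t$ on $[0,1/2]$ gives
$$\mathrm E_\xi\, e^{|PV_1\xi|^2/64}=\det\Big(I-\frac{V_1^{\mathsf T}PV_1}{32}\Big)^{-1/2}\le e^{\|PV_1\|_F^2/32}\le\prod_{i=1}^\ell e^{|Pe_i|^2/32}.$$
We have $\mathrm E|Pe_i|^2=\rho/k$, and $e^t\le1+2t$ on $[0,1]$. So the expectation of the product is at most $\exp\{\ell\rho/(16k)\}$.

By Jensen's inequality, every function $\phi$ of Bob's input satisfies $\mathrm E(\phi\mid\mathcal B)\le\ln(1/\Pr(\mathcal B))+\ln\mathrm Ee^\phi$. Applying this separately to each transcript yields
$$\mathrm E\big(|PV_1\xi|^2\mid\Pi\big)\le64\ln\frac1{\Pr(\mathcal B)}+\frac{4\ell\rho}k.$$
Together with (4) and (6), this gives
$$\mathrm E|PV\xi|^2\le2\,\mathrm E|PV_1\xi|^2+2\,\mathrm E|V_2\xi|^2\le128b+\frac{64\ell a}k+\frac\ell4\le\frac\ell2.$$
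Substituting into (5) proves the lemma. ∎

**Proof of Theorem 3.1.** Put $\tau=\tau_{k+1}>0$, and let $\mu,\nu$ attain it. We use an accurate protocol to estimate the variable $Z$ of Lemma A.1.

*(i) Construction of the inputs.* Define $T:L^2(\mu)\to L^2(\nu)$ by $(Tu)(y)=\sum_x\mu(x)u(x)f(x,y)$. We have $\|Tu\|\ge\tau\|u\|$ on a subspace of dimension $k+1$. That subspace contains a $k$-dimensional space $U$ of functions with $\mu$-mean zero.

Choose an orthonormal basis $v_1,\dots,v_k$ of $TU$, and choose $u_j\in U$ with $Tu_j=\tau v_j$. Then $\|u_j\|\le1$. Write $v(y)=(v_1(y),\dots,v_k(y))$.

Alice holds $G\sim N(0,I_k)$. Bob holds $\xi\sim N(0,I_\ell)$ and independent draws $Y_1,\dots,Y_\ell$ from the distribution $\nu(y)|v(y)|^2/k$. The unit vectors $e_i=v(Y_i)/|v(Y_i)|$ satisfy $\mathrm E\,e_ie_i^{\mathsf T}=I_k/k$. The parties form the signed measures
$$\alpha(x)=\frac{\mu(x)}{\sqrt k}\sum_jG_ju_j(x),\qquad\beta=\frac1\ell\sum_i\frac{\sqrt k\,\xi_i}{|v(Y_i)|}\,\delta_{Y_i}.$$
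Here $\alpha$ has total mass zero. Cauchy–Schwarz gives $\mathrm E\|\alpha\|_1\le1$ and $\mathrm E\|\beta\|_1\le\mathrm E_\nu|v|/\sqrt k\le1$. Moreover,
$$\sum_{x,y}\alpha(x)f(x,y)\beta(y)=\frac\tau\ell\langle G,V\xi\rangle=\frac{\tau Z}{\sqrt\ell}. \tag{7}$$

*(ii) Reduction to distributions.* Let $\eta=10^{-6}$ and fix $x_0\in\mathcal X$. If $\|\alpha\|_1\le1/\eta$, Alice forms the distributions
$$p^\pm=\eta\alpha^\pm+(1-\eta\|\alpha\|_1/2)\,\delta_{x_0},$$
where $\alpha^\pm$ are the positive and negative parts of $\alpha$. Then $\alpha=(p^+-p^-)/\eta$. Otherwise she takes $p^\pm=\delta_{x_0}$. Bob writes $\beta=b^+q^+-b^-q^-$, with distributions $q^\pm$ and nonnegative numbers satisfying $b^++b^-=\|\beta\|_1$.

For each of the four pairs $(p^\pm,q^\pm)$, they run the protocol $r$ times and Bob takes the median. For a sufficiently large absolute constant $r$, each median has error above $\varepsilon$ with probability at most $\eta$.

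By Markov's inequality, with probability at least $1-6\eta$ all four medians are accurate and $\|\alpha\|_1,\|\beta\|_1\le1/\eta$. On this event Bob obtains (7) to within $2\varepsilon/\eta^2$. Set
$$c_0=\min\{\eta^3/2,\ 1/(4096r)\}.$$
Then, on the same event, he obtains $Z$ to within $\eta$.

*(iii) Mean squared error.* Since $\operatorname{tr}(V^{\mathsf T}V)=\ell$, we have $\mathrm EZ^4=3\,\mathrm E|V\xi|^4/\ell^2\le9$. Clip $Z$ and Bob's estimate to $[-\eta^{-1/4},\eta^{-1/4}]$, obtaining $\bar Z$ and $\widehat Z$. Then
$$\mathrm E(Z-\bar Z)^2\le9\sqrt\eta,\qquad\mathrm E(\bar Z-\widehat Z)^2\le\eta^2+24\sqrt\eta\le25\sqrt\eta.$$
Hence $\mathrm E(Z-\widehat Z)^2\le64\sqrt\eta<1/4$.

If the original protocol met both message bounds, the $4r$ runs would use at most $k/1024$ bits from Alice and $\ell/1024$ bits from Bob. This contradicts Lemma A.1. ∎

The next lemma turns a bound on minors into an approximation of all columns.

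**Lemma A.2.** *Suppose that every $k\times k$ minor of $g:\mathcal X\times\mathcal Y\to\mathbb R$ has absolute value at most $D^k$. For every $p$, there is a subspace of dimension at most $k$ whose $L^2(p)$ distance from every column of $g$ is at most $D\sqrt{e/k}$.*

*Proof.* For $j=1,\dots,k$, choose a column $g(\cdot,y_j)$ farthest from the span of those already chosen, and call its distance $d_j$. Then $d_1\ge\dots\ge d_k$, and every column is within $d_k$ of the final span.

The Gram determinant of the chosen columns is $\prod_jd_j^2$. For independent $X_1,\dots,X_k\sim p$, the Cauchy–Binet formula gives
$$d_k^{2k}\le\prod_jd_j^2=\frac1{k!}\,\mathrm E\big(\det[g(X_i,y_j)]_{i,j}\big)^2\le\frac{D^{2k}}{k!}.$$
The claim follows from $k!\ge(k/e)^k$. ∎

**Proof of Proposition 3.3.** If $f$ has rank below $2k$, its column space satisfies (1). Assume otherwise, so that $\Delta_k,\Delta_{2k}>0$.

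Let $M$ be a $2k\times2k$ submatrix attaining $\Delta_{2k}$. The product $\sigma_1(M)\cdots\sigma_k(M)$ is the operator norm of the matrix of $k\times k$ minors of $M$. That matrix has order $\binom{2k}k\le4^k$, so the product is at most $(4\Delta_k)^k$. Each remaining singular value is at most $2ks_k$. Therefore
$$\Delta_{2k}^2\le8k\,s_k\,\Delta_k. \tag{8}$$

Choose rows $I$ and columns $J$ attaining $\Delta_k$, and form the Schur complement
$$g(x,y)=f(x,y)-f(x,J)\,f(I,J)^{-1}f(I,y).$$
Every nonzero $k\times k$ minor of $g$ is, up to sign, a $2k\times2k$ minor of $f$ divided by $\det f(I,J)$. By (8), its absolute value is at most $(8ks_k)^k$.

Apply Lemma A.2 to $g$, and add the $k$ columns of $f$ indexed by $J$ to the resulting subspace. This proves (1), since $8\sqrt e<14$.

For (2), fix $\mu,\nu$ and apply (1) with $p=\mu$. The weighted matrix is within Frobenius distance $14\sqrt k\,s_k$ of a matrix of rank at most $2k$. Its singular values therefore satisfy
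$$j\sigma_{2k+j}^2\le\sum_{i>2k}\sigma_i^2\le196\,k s_k^2. \qquad ∎$$

**Proof of Proposition 3.4.** We first fix a distribution $\nu$ on $\mathcal Y$ and find a deterministic $\widehat p$ that is accurate on average over $\nu$.

Let $S$ be given by Proposition 3.3, and let $S'$ be spanned by $S$ and the constant function. Write $f(\cdot,y)=\phi_y+z(\cdot,y)$, where $\phi_y$ is a nearest point of $S$ in $L^2(p)$. Regard $z_x=z(x,\cdot)$ as an element of $L^2(\nu)$. By (1),
$$\sum_xp(x)\|z_x\|^2\le196\,k\tau_k^2. \tag{9}$$

Put $w^0=kp$, $a_x=\lfloor w^0_x\rfloor$ and $b_x=\lceil w^0_x\rceil$. Consider the polytope
$$\mathcal W=\Big\{w:\ a_x\le w_x\le b_x\text{ for all }x,\quad\sum_x(w_x-w_x^0)\phi(x)=0\text{ for all }\phi\in S'\Big\}$$
and the function
$$\Psi(w)=\Big\|\sum_x(w_x-w^0_x)z_x\Big\|^2+2\sum_x(w_x-a_x)(b_x-w_x)\|z_x\|^2.$$
Among the minimizers of $\Psi$ on $\mathcal W$, choose $w$ with the fewest noninteger coordinates. Let $A$ be the set of those coordinates. We claim that $|A|\le4k+2$.

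Suppose not. For $x\in A$, write $z_x=\|z_x\|\bar z_x$ with $\bar z_x$ a unit vector, chosen arbitrarily if $z_x=0$. The Gram matrix of the $\bar z_x$ has trace $|A|$, so at most $|A|/2$ of its eigenvalues exceed $2$.

Since $|A|/2+2k+1<|A|$, there is a nonzero vector $u$ supported on $A$ with two properties:

- $\sum_xu_x\phi(x)=0$ for all $\phi\in S'$;
- $(u_x\|z_x\|)_{x\in A}$ is orthogonal to all eigenvectors whose eigenvalue exceeds $2$.

The second property gives $\|\sum_xu_xz_x\|^2\le2\sum_xu_x^2\|z_x\|^2$. Thus $\Psi$ is concave along the line $w+tu$. By the first property, this line meets $\mathcal W$ in a segment with $w$ in its interior. One endpoint is then also a minimizer, and it has fewer noninteger coordinates. This contradiction proves the claim.

Since $S'$ contains the constants, $\sum_xw_x=k$. Hence $\widehat p=w/k$ is a distribution. At most $k$ coordinates of $w$ are positive integers, so $\widehat p$ has at most $5k+2\le7k$ atoms.

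The distribution $\widehat p$ integrates each $\phi_y$ exactly. Also $(w^0_x-a_x)(b_x-w^0_x)\le w^0_x$. Thus (9) gives
$$\|\widehat h-h\|^2_{L^2(\nu)}\le\frac{\Psi(w)}{k^2}\le\frac{\Psi(w^0)}{k^2}\le\frac2k\sum_xp(x)\|z_x\|^2\le(20\tau_k)^2.$$

It remains to remove the dependence on $\nu$. Let $\mathcal E\subseteq\mathbb R^{\mathcal Y}$ be the convex hull of the vectors $(\{\widehat h(y)-h(y)\}^2)_y$, as $\widehat p$ ranges over distributions with at most $7k$ atoms. This set is compact, and we have shown that
$$\max_\nu\min_{e\in\mathcal E}\langle\nu,e\rangle\le(20\tau_k)^2.$$
By the minimax theorem, some $e\in\mathcal E$ has all coordinates at most $(20\tau_k)^2$. A finite convex combination representing $e$ is the required law of $\widehat p$. ∎

**Proof of Proposition 4.1.** The bit counts follow from the description of the algorithm. Rounding changes $\widehat p$ by at most $\eta$ in $\ell_1$ norm, so each term of (3) changes by at most $\eta$.

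Let $\ell\ge1$. Conditional on $\widehat p$, the estimator $\widehat\theta$ is unbiased and has variance at most $\mathrm E_q(h-\widehat h)^2/\ell$. For $\ell=0$, Jensen's inequality gives $(\widehat\theta-\theta)^2\le\mathrm E_q(h-\widehat h)^2$. In both cases, average over $\widehat p$ and apply Proposition 3.4. ∎

**Proof of Theorem 5.1.** By (2), there is an absolute integer $\lambda$ such that
$$\tau_{\lambda m}\le\min\{c_0,1/80\}\,\tau_m\qquad\text{for all }m\ge1. \tag{10}$$

*Upper bounds.* Take $\eta=\varepsilon/8$. In the interactive case, take $k=K_\varepsilon+1$ and $\ell=6400k$, and note that $\tau_k<\varepsilon\sqrt k$. In the one-way case, take $k=\lambda(K^\to_\varepsilon+1)$ and $\ell=0$, so that $\tau_k<\varepsilon/80$.

In both cases Proposition 4.1 gives $\mathrm E(\widehat\theta-\theta)^2\le\varepsilon^2/16$. Hence $|\widehat\theta-\theta|\le\varepsilon/2$ with probability at least $3/4$. Rounding adds at most $\varepsilon/4$.

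*Lower bounds.* By decreasing $c$, it suffices to treat the case in which the relevant count $K$ exceeds a large absolute constant.

For $K=K_\varepsilon$, take $k=K-1$ and $\ell=\lfloor c_0^2K\rfloor$. Then $1\le\ell\le k$ and $c_0\tau_K/\sqrt\ell\ge\varepsilon$. Theorem 3.1 gives $\bar R_\varepsilon>c_0\ell$.

For $K=K_\varepsilon^\to$, put $m=\lfloor K/\lambda\rfloor$. By (10), $\varepsilon\le\tau_{\lambda m}\le c_0\tau_m$. Theorem 3.1 with $k=m-1$ and $\ell=1$ gives $\bar R^\to_\varepsilon>c_0(m-1)$. ∎

**Proof of Proposition 5.3.** Fix $\mu,\nu$, and apply Lemma A.2 to $f$ with $p=\mu$. The weighted matrix is within Frobenius distance $\Delta_k\sqrt{e/k}$ of a matrix of rank at most $k$. Hence $k\sigma_{2k}^2\le e\Delta_k^2/k$, which proves the upper bound. The lower bound is (8) if $\Delta_{2k}>0$, and is trivial otherwise. ∎

For Theorem 6.1 we use sparse random matrices.

**Lemma A.3.** *Fix $\gamma\in(0,1]$. For all sufficiently large $N$, there is an $N\times N$ Boolean matrix $B$ with the following properties.*

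1. *Every $k\times k$ submatrix has at most $C_\gamma k^{1+\gamma}$ ones. If $\gamma=1/2$ and $k\le N^{1/3}$, it has at most $12k$ ones.*
2. *$\sigma_j(B)\ge N^{\gamma/2}/6$ for all $j\le N/8000$.*
3. *$R(B)\ge(\gamma/2)\log_2N-O(1)$.*

*Proof.* Let the entries be independent Bernoulli variables with mean $\rho=N^{\gamma-1}/2$. Put $D=N\rho$, which is at least one for large $N$. Let $W$ have entries $B_{xy}-\rho$.

*Property 1.* A fixed $k\times k$ submatrix has at least $u\ge k^2\rho$ ones with probability at most $(ek^2\rho/u)^u$. There are at most $(eN/k)^{2k}$ such submatrices.

For $\gamma<1$, take $C_\gamma=\max\{10,2/(1-\gamma)\}$ and $u=C_\gamma k^{1+\gamma}$. The total failure probability is at most
$$\sum_{k=1}^N\Big(\frac{eN}k\Big)^{2k}\Big\{\frac e{2C_\gamma}\Big(\frac kN\Big)^{1-\gamma}\Big\}^{C_\gamma k}\le\sum_{k\ge1}\{e^2(e/20)^{10}\}^k<0.01.$$
For $\gamma=1$ the bound is trivial. For $\gamma=1/2$ and $k\le N^{1/3}$, take $u=12k$. The failure probability is at most $\sum_kN^{2k}(eN^{-1/6}/24)^{12k}<0.01$.

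*Property 3.* Write $W(Q)$ for the sum of $W$ over a rectangle $Q$. Bernstein's inequality gives $\Pr\{|W(Q)|>3N\sqrt D\}\le2e^{-9N/4}$. There are at most $4^N$ rectangles. So, with probability tending to one,
$$|W(Q)|\le3N\sqrt D\qquad\text{for all }Q. \tag{11}$$

On this event, the fraction of all ones lying in $Q$ is $|Q|/N^2+O(D^{-1/2})$. The same holds for zeros, since $1-\rho\ge\rho$. Give mass $1/2$ uniformly to the ones and mass $1/2$ uniformly to the zeros. Under this distribution, the masses of ones and zeros in any rectangle differ by $O(D^{-1/2})$.

The discrepancy method states that a bound $\zeta$ on this difference implies $R(B)\ge\log_2\{1/(3\zeta)\}$ (Kushilevitz and Nisan, 1997, Chapter 3). This proves Property 3.

*Property 2.* Expanding the trace gives
$$\mathrm E\operatorname{tr}\{(WW^{\mathsf T})^2\}\le2N^3\rho^2+N^2\rho\le3ND^2.$$
So $\sum_j\sigma_j(W)^4\le30ND^2$ with probability at least $0.9$. On (11), for large $N$, the matrix $B$ has at least $ND/2$ ones, and hence $\|W\|_F^2\ge ND/8$.

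Singular values below $\sqrt D/4$ contribute at most $ND/16$ to $\|W\|_F^2$. By Cauchy–Schwarz, the number of other singular values is at least
$$\frac{(ND/16)^2}{30ND^2}=\frac N{7680}.$$
Since $B-W$ has rank one, Property 2 follows for large $N$. The three properties therefore hold together with positive probability. ∎

**Proof of Theorem 6.1.** A Boolean $k\times k$ matrix $M$ with $u$ ones satisfies
$$|\det M|^{1/k}\le\sqrt{u/k}, \tag{12}$$
by the arithmetic–geometric mean inequality for its squared singular values.

Suppose first that $\kappa>2/3$, and put $\gamma=3-2/\kappa$. Let $f_n$ be block diagonal, with one block from Lemma A.3 for each sufficiently large $N=2^i\le2^{n-1}$. Pad it with zeros to order $2^n$. The largest block shows that the rank is $\Omega(2^n)$ and that $R(f_n)=\Theta(n)$.

Suppose a $k\times k$ submatrix takes $k_i$ rows and $k_i'$ columns from block $i$. Its number of ones is at most
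$$\sum_iC_\gamma\max(k_i,k_i')^{1+\gamma}\le C_\gamma(2k)^{1+\gamma}.$$
By (12) and Proposition 5.3, $\tau_k=O(k^{\gamma/2-1})$.

Conversely, let $k\le2^{n-1}/8000$, and take the smallest block with $N\ge8000k$. Then $N=O(k)$. Uniform weights on this block give
$$\tau_k\ge N^{\gamma/2-1}/6=\Omega(k^{\gamma/2-1}).$$
Since $\kappa=2/(3-\gamma)$, it follows that $K_\varepsilon+1\asymp\varepsilon^{-\kappa}$ in the stated range.

For $\kappa=2/3$, let $f_n$ be the matrix of Lemma A.3 with $\gamma=1/2$ and $N=2^n$. Again the rank is $\Omega(N)$ and $R(f_n)=\Theta(n)$. For $k\le N^{1/3}$, (12) gives $\Delta_k\le\sqrt{12}$. Also $\Delta_{2k}\ge1$, since some minor of order $2k$ is a nonzero integer.

Proposition 5.3 now gives $\tau_k\asymp1/k$ for $k\le N^{1/3}$. As $\varepsilon^{-2/3}\le N^{2/9}$, we obtain $K_\varepsilon+1\asymp\varepsilon^{-2/3}$.

In both cases $L=O(n)$, and Theorem 5.1 completes the proof. ∎

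**Proof of Theorem 6.3.** Inequality (2) and Proposition 5.3 extend to infinite matrices by taking suprema over finite submatrices.

*Part 1.* Infinite VC dimension means that every finite Boolean matrix is a submatrix. The $0/1$ version of an $N\times N$ Hadamard matrix has $\sigma_{N-1}\ge\sqrt N/2$. Taking $N$ to be a power of two gives $\tau_k\asymp k^{-1/2}$.

*Part 2.* Haussler (1995) proved that, under any distribution, a family of VC dimension $d$ with pairwise symmetric differences of measure at least $\rho$ has at most $e(d+1)(2e/\rho)^d$ members.

Thus, for any $\mu$, there are at most $k$ columns such that every column is within $L^2(\mu)$ distance $O_d(k^{-1/(2d)})$ of one of them. The Frobenius argument used for (2) gives $\tau_{2k}=O_d(k^{-1/2-1/(2d)})$. The bound on $K_\varepsilon$ follows.

*Part 3.* We use two published bounds:

- Lovász, Spencer and Vesztergombi (1986) proved that $\Delta_k\le2H(k)$.
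- Matoušek (2013) proved that $m$ sets on $k$ points have discrepancy at most $O(\log(mk)\sqrt{\log k})\max_{j\le k}\Delta_j$.

By the Sauer–Shelah lemma, $k$ points induce only $k^{O(1)}$ distinct sets here. The first bound and Proposition 5.3 give
$$\tau_k\le k^{\delta-1+o(1)}. \tag{13}$$

If $\delta=0$, infinite rank gives $\Delta_{2k}\ge1$. Proposition 5.3 then yields $\tau_k\ge1/\{16kH(k)\}=k^{-1-o(1)}$.

If $\delta>0$, the second bound gives an index $j\le k$ with $\Delta_j\ge k^{\delta-o(1)}$. The first bound forces $j=k^{1-o(1)}$. Uniform weights on a submatrix attaining $\Delta_j$ give, with $t=\lfloor j/2\rfloor$,
$$(\Delta_j/j)^j\le\tau_1\cdots\tau_j\le(\tau_1\cdots\tau_t)\,\tau_t^{\,j-t}.$$
By (13) and Stirling's formula, $(\tau_1\cdots\tau_t)^{1/t}\le k^{\delta-1+o(1)}$. Therefore $\tau_t\ge k^{\delta-1-o(1)}$, where $t=k^{1-o(1)}$.

For a large index $i$ and a fixed $\zeta>0$, apply this with $k=\lceil i^{1+\zeta}\rceil$. Then $t\ge i$, so $\tau_i\ge\tau_t$. Letting $\zeta\to0$ gives $\tau_i\ge i^{\delta-1-o(1)}$.

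In both cases $\tau_i=i^{\delta-1+o(1)}$, and the formulas for $K_\varepsilon$ and $K_\varepsilon^\to$ follow from their definitions. ∎

## Appendix B. Parallel Results for Boolean Functions with Short One-Way Protocols

For Boolean $f$, let $r$ be the larger of its two one-way public-coin communication complexities. As in the debiasing protocol of Gopalan et al. (2025), points can be replaced by one-way messages.

**Proposition B.1.** *For Boolean $f$, both upper bounds of Theorem 5.1 hold with $L$ replaced by $(r+1)\log_2(1/\varepsilon)$.*

*Proof.* Use the parameters from the proof of Theorem 5.1. Since $\tau_j\le j^{-1/2}$, we have $k=O(\varepsilon^{-2})$. It suffices to round the $7k$ weights to within $\eta/(7k)$, which takes $O(\log(1/\varepsilon))$ bits each.

Replace each transmitted point by its one-way message. Use fresh public coins, and amplify so that the error probability is at most $\varepsilon/1000$ for each input of the receiver. The receiver decodes that message against every point of their own domain.

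Expression (3) is a signed sum of three weighted averages of entries of $f$. Each has total weight at most one, and the weights are independent of the new coins. Decoding therefore changes it by at most $3\varepsilon/1000$ in expected absolute value. The change exceeds $\varepsilon/4$ with probability at most $0.012$.

Rounding contributes at most $\varepsilon/4$, and $|\widehat\theta-\theta|>\varepsilon/2$ with probability at most $1/4$. The total failure probability is below $1/3$. ∎
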